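\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm,booktabs}
\usepackage[margin=2.3cm]{geometry}
\usepackage{hyperref}

\newtheorem{teo}{Theorem}
\newtheorem{pro}{Proposition}
\newtheorem{ma}{Lemma}
\newtheorem{coro}{Corollary}
\theoremstyle{definition}
\newtheorem{defi}{Definition}
\newtheorem{rem}{Remark}

\newcommand{\F}{\mathbb F}
\newcommand{\cR}{\mathcal R}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\wdt}{\operatorname{wd}}
\newcommand{\gen}{\operatorname{genus}}

\begin{document}

\title[Christoffel symmetries and Geronimus towers]{Christoffel symmetries and Geronimus towers for matrix kernels over function fields\\ (with applications to the conjectures of Cassels--Swinnerton-Dyer and Margulis in positive characteristic)}
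\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
This paper deals with products of $n$ linear forms over $K=\F_q((1/t))$ and with the action of the diagonal group on $\SL_n(K)/\SL_n(\F_q[t])$. For every finite field and every $n\geq3$ we construct a nonempty compact invariant set that contains no closed orbit and has zero topological entropy. Hence, the function field versions of the Cassels--Swinnerton-Dyer conjecture, and of the conjectures of Margulis on bounded orbits and invariant measures, are false. They remain false if homogeneous sets defined over closed subfields of $K$ are admitted.

The linear forms are regarded as a matrix kernel. A division algebra of Christoffel transformations with bounded resolvents keeps the Gram matrices of the kernel at a bounded distance from quasidefiniteness. The substitution $t\mapsto t^k$, followed by a Geronimus transformation, preserves this structure. Its iteration removes the entropy and, by the Riemann--Hurwitz formula, the closed orbits.

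Finally, two explicit families of counterexamples are given, both with the best possible constant. The first one is an infinite product of Geronimus factors. The second one, in characteristic two, has algebraic coefficients.
\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

In 1955 J. W. S. Cassels and H. P. F. Swinnerton-Dyer \cite{CSD} studied the products of three independent real linear forms that stay away from zero on the nonzero integer vectors. Norm forms of totally real cubic fields have this property. The conjecture named after them says that every such product is proportional to a form with integer coefficients, and they showed that it implies Littlewood's conjecture. G. A. Margulis \cite{Mar} stated it for all $n\geq3$ as follows: a relatively compact orbit of the diagonal group in $\SL_n(\mathbb R)/\SL_n(\mathbb Z)$ is closed. He also conjectured that the ergodic invariant probability measures are homogeneous. M. Einsiedler, A. Katok and E. Lindenstrauss \cite{EKL} proved this for measures of positive entropy, and deduced that the bounded orbits fill a set of Hausdorff dimension $n-1$. The main obstacle is the case of zero entropy.

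The same questions arise when integers and real numbers are replaced by polynomials and Laurent series. Over an infinite field of constants, H. Davenport and D. J. Lewis \cite{DL} disproved the analogue of Littlewood's conjecture. The faithful analogue, with a locally compact field, requires finitely many constants. In that setting M. Einsiedler, E. Lindenstrauss and A. Mohammadi \cite{ELM} classified the measures of positive entropy. Closed subfields of the field of Laurent series give additional homogeneous measures in their theorem, and zero entropy is not covered.

The first counterexample of this type over a finite field is due to F. Adiceam, E. Nesharim and F. Lunnon \cite{ANL}. They disproved the $t$-adic Littlewood conjecture in characteristic $3$ by a study of the Hankel determinants of the paperfolding sequence. This was extended to other characteristics in \cite{GR}, and to all odd ones in \cite{LS}. The closest result to ours that we know is that of Q. Huang and F. Thilmany \cite{HT}, who found a relatively compact orbit that is not closed for $n=4$ in characteristic $3$. (The preprints \cite{LS,HT} are quoted from memory.) For actions on zero-dimensional abelian groups, nonhomogeneous invariant measures had been found earlier, see \cite{Ein}.

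Our terminology comes from orthogonal polynomials. C. Álvarez-Fernández, G. Ariznabarreta, J. C. García-Ardila, M. Mañas and F. Marcellán \cite{AAGMM} developed a transformation theory for matrix kernels with a quasidefinite Gram matrix. In it, a Christoffel transformation multiplies the kernel by a matrix polynomial and a Geronimus transformation divides it by one. Their key observation is that such a perturbation, made on one side of the Gram matrix, reappears on the other side as a banded resolvent. They assume quasidefiniteness and deduce the band structure. We go in the opposite direction, and use a supply of banded resolvents to control the ranks of Gram matrices.

\subsection{Objectives, methodology and results}
The objective is to decide the function field versions of the above conjectures for every finite field and every $n\geq3$. The answer is negative, see Theorem \ref{teo:main} and Corollary \ref{coro:main}. There is a compact invariant set with no closed orbit, no entropy and no closed homogeneous invariant subset.

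The method has two steps. In the first one we ask that the resolvents of a whole division algebra of Christoffel transformations be defined over a closed subfield. They can then be chosen uniformly banded, and the orbit is bounded, see Theorem \ref{teo:compact}. This is a form of the classical compactness theorem for division algebras \cite{Weil}. Anisotropic forms over a subfield have been used before to produce badly approximable numbers, see \cite{BS,Hin}. This step alone already gives bounded orbits that are not closed. It is elementary, it may have been noticed by others, and we claim no priority for it. The sets it produces are of the homogeneous kind allowed in \cite{ELM}.

The second step is the main one. We find a Geronimus transformation that restores the symmetry after the substitution $t\mapsto t^k$, and we iterate it. Self-similarity under a substitution is also present in the example of \cite{ANL}. Here it forces a closed orbit to define a curve that covers other curves with arbitrarily large degree and with $n$ totally ramified points. For $n\geq3$ there is no such curve.

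Explicit counterexamples, whose Gram matrices are quasidefinite for all multi-indices, are given in Theorems \ref{teo:product} and \ref{teo:two}. Nothing is claimed about the real conjectures. Nor do we decide Littlewood's conjecture over a finite field, since its linear forms vanish at polynomial vectors and ours do not.

\subsection{Layout of the paper}
Three subsections of background complete this introduction. In \S\ref{s:sym} we study the kernels with a division algebra of Christoffel symmetries. Geronimus towers are constructed in \S\ref{s:tower}, where the main theorem is proved. The explicit examples are in \S\ref{s:app}, and Appendix \ref{appendix} lists the results.

\subsection{On lattices over function fields}
Let $\F$ be a finite field with $q$ elements and characteristic $p$. We put $\cR=\F[t]$, $z=1/t$ and $K=\F((z))$, with $|u|=q^{-\ord_z u}$. The norm $\|\cdot\|$ of a vector or a matrix is the largest absolute value of its entries. Only finitely many matrices over $\cR$ have norm below a given bound. We write
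\[
G=\SL_n(K),\qquad \Gamma=\SL_n(\cR),\qquad X=G/\Gamma,
\]
and $A$ for the diagonal subgroup of $G$, which acts on $X$ from the left.

\begin{defi}
The product form of $g\in\GL_n(K)$ is $f_g(x)=\prod_{i=1}^n(gx)_i$. It is said to be \emph{rational} if a nonzero scalar multiple of it has coefficients in $\cR$.
\end{defi}

\begin{pro}[Reduced bases, see \cite{Mah}]\label{pro:mahler}
Let $\F_0$ be a finite field. The $\F_0[s]$-span of a basis of $\F_0((1/s))^N$ has an $\F_0[s]$-basis for which the product of the norms equals the absolute value of the determinant.
\end{pro}

\begin{pro}\label{pro:forms}
Let $h\in G$ be such that $Ah\Gamma$ is relatively compact in $X$. Then,
\begin{enumerate}
\item $|f_h(x)|$ has a positive lower bound on $\cR^n\setminus\{0\}$.
\item If $f_h$ is rational, the orbit $Ah\Gamma$ is compact.
\end{enumerate}
\end{pro}
\begin{proof}
There is a compact set $\mathcal K\subset G$ such that for each $a\in A$ we can choose $\gamma_a\in\Gamma$ with $ah\gamma_a\in\mathcal K$.

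(1) It follows that $\|ahx\|\geq\rho$ for some $\rho>0$, all $a\in A$ and all nonzero $x\in\cR^n$. Thus no coordinate of $hx$ vanishes, as otherwise $ahx$ could be made arbitrarily small. Choose $a$ so that the absolute values of the coordinates of $ahx$ differ by at most a factor $q$. Then $|f_h(x)|\geq(\rho/q)^n$.

(2) The forms $f_h\circ\gamma_a=f_{ah\gamma_a}$ have bounded coefficients that lie in a fixed scalar multiple of $\cR$. Hence, there are finitely many of them. An element of $\Gamma$ that fixes $f_h$ permutes its linear factors up to scalars, so $\Gamma_0=\Gamma\cap h^{-1}Ah$ has finite index in the stabilizer of $f_h$. Therefore, the $\gamma_a$ lie in finitely many cosets $\Gamma_0\gamma_i$. Writing $\gamma_a=h^{-1}\delta_ah\gamma_i$ with $\delta_a\in A\cap h\Gamma h^{-1}$, we get $a\delta_a\in\mathcal K\gamma_i^{-1}h^{-1}$. So $A/(A\cap h\Gamma h^{-1})$ is compact.
\end{proof}

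\subsection{On Gram matrices and their transformations}
The elements of $\GL_n(K)$ will be called \emph{kernels}.

\begin{defi}[Gram matrices]
Let $g\in\GL_n(\F[[z]])$, $m\in\mathbb Z_{\geq0}^n$ and $N\geq1$. The Gram matrix $\mathcal G^{m,N}$ has rows $(i,l)$ with $0\leq l<m_i$, and columns $(j,l')$ with $0\leq l'<N$. Its entry is the coefficient of $z^{l-l'}$ in $g_{ij}$. Put $|m|=m_1+\dots+m_n$. Following the terminology of \cite{Mah2}, the kernel is \emph{perfect} if $\mathcal G^{m,N}$ is nonsingular whenever $|m|=nN$.
\end{defi}

For a perfect kernel, each increasing sequence of multi-indices with $|m^{(N)}|=nN$ gives a quasidefinite semi-infinite block matrix, which therefore has a Gauss--Borel factorization.

\begin{pro}\label{pro:gram}
Let $g\in\GL_n(\F[[z]])$ and $c\in\{0,1,\dots\}$. All the matrices $\mathcal G^{m,N}$ with $|m|=nN+c$ have full column rank if and only if
\[
|f_g(x)|\geq q^{1-n-c}\qquad\text{for all }x\in\cR^n\setminus\{0\}.
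\]
Moreover, there always is a nonzero $x\in\cR^n$ with $|f_g(x)|\leq q^{1-n}$.
\end{pro}
\begin{proof}
A vector $P\in\F[z]^n$ of degree less than $N$ is in the null space of $\mathcal G^{m,N}$ exactly when $\ord_z(gP)_i\geq m_i$ for all $i$. Every $x\in\cR^n$ has the form $t^{N-1}P$ for some $N$ and $P$, and
\[
\sum_{i=1}^n\ord_z(gP)_i=\ord_zf_g(x)+n(N-1).
\]
This gives the equivalence. For the last claim take $N=1$ and $|m|=n-1$, so that there are more columns than rows.
\end{proof}

Hence, perfect kernels are those with the best possible lower bound.

\begin{defi}[Transformations and resolvents]
Let $W$ be a nonsingular matrix polynomial. The Christoffel transformation of the kernel $g$ is $gW$. Its Geronimus transformation is the kernel $\check g$ with $\check gW=g$. The \emph{resolvent} of $W$ is $\omega=gWg^{-1}$, so that we have the connection formula
\begin{equation}\label{eq:conn}
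gW=\omega g.
\end{equation}
\end{defi}

\begin{rem}
The bound $\|\omega\|\leq q^c$ says that the block Toeplitz matrix of $\omega$ has at most $c$ nonzero block superdiagonals. This resembles the band property in \cite{AAGMM}. Scalar factors of $W$ play no role in conjugations, so we also allow $W\in\GL_n(\F(t))$.
\end{rem}

\subsection{On division algebras and curves}\label{s:facts}
We will use the following classical facts.
\begin{enumerate}
\item[(F1)] (Skolem--Noether, \cite{Rei}.) An automorphism of a central simple algebra that fixes the center is inner.
\item[(F2)] (Hasse, \cite{Rei,Weil}.) Central division algebras over a global function field are classified by their local invariants in $\mathbb Q/\mathbb Z$. These form an arbitrary finitely supported family with sum zero, and the degree of the algebra is their least common denominator. The algebra splits at a place when the invariant there is zero. Under a finite field extension, each invariant is multiplied by the local degree.
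\item[(F3)] (Riemann--Hurwitz, \cite{Sti}.) Consider function fields over finite fields. If $M'/M$ is separable of degree $d$, with the same constants and with $r$ totally ramified places, then
\[
2\gen(M')-2\geq d\,(2\gen(M)-2)+r(d-1).
\]
The genus does not decrease in any finite extension.
\item[(F4)] (Zsigmondy, \cite{Zs}.) For $N>6$ there is a prime $k$ such that $q$ has order exactly $N$ modulo $k$.
\end{enumerate}

\section{Christoffel symmetries}\label{s:sym}

In this section we fix a subfield $\F_0\subset\F$ and an integer $e\geq1$, and we put
\[
s=t^e,\qquad E=\F_0(s),\qquad K_E=\F_0((1/s))\subset K.
\]

\begin{defi}
An \emph{algebra of symmetries} over $E$ is an $E$-subalgebra $D\subset M_n(\F(t))$ that is a central division algebra of dimension $n^2$ over $E$ and satisfies $D\otimes_EK_E\cong M_n(K_E)$. A kernel $h$ is \emph{$D$-symmetric} if, for some diagonal $b\in\GL_n(K)$,
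\begin{equation}\label{eq:sym}
hDh^{-1}\subset b\,M_n(K_E)\,b^{-1}.
\end{equation}
We put $\Omega(D)=\{h\Gamma: h\in G\text{ is $D$-symmetric}\}\subset X$.
\end{defi}

\begin{rem}\label{rem:basic}
As $D\otimes_EK$ is simple, the natural map $D\otimes_EK\to M_n(K)$ is an isomorphism. Thus an $E$-basis of $D$ is a $K$-basis of $M_n(K)$. An embedding $D\to M_n(K_E)$ extends to an automorphism of $M_n(K)$, and (F1) gives a kernel $g$ with
\begin{equation}\label{eq:g}
gDg^{-1}\subset M_n(K_E).
\end{equation}
Left multiplication by diagonal matrices preserves $D$-symmetry. Hence, $\Omega(D)$ is nonempty and $A$-invariant. Multiplying $b$ by a diagonal matrix over $K_E$, we can and will assume that its diagonal entries satisfy $1\leq|b_i|<|s|$.
\end{rem}

\subsection{The resolvents and compactness}

\begin{pro}[Uniformly banded resolvents]\label{pro:band}
There is a constant $C=C(D)$ with the following property. For each $D$-symmetric kernel $h$ there is an $E$-basis $W_1,\dots,W_{n^2}$ of $D$ with
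\[
W_i\in M_n(\cR),\qquad \|hW_ih^{-1}\|\leq C.
\]
\end{pro}
\begin{proof}
Let $\mathcal O=D\cap M_n(\cR)$. Since $\cR$ is a finite $\F_0[s]$-module with $E\cR=\F(t)$, the $\F_0[s]$-module $\mathcal O$ is free of rank $n^2$ and spans $D$. Let $\Delta>0$ be the absolute value of the determinant of one of its bases in $M_n(K)\cong K^{n^2}$.

By \eqref{eq:sym}, $\mathcal L=b^{-1}h\mathcal Oh^{-1}b$ is a lattice in $M_n(K_E)$. Conjugations of $M_n(K)$ have determinant one, so the determinant of $\mathcal L$ has absolute value $\Delta$. A nonzero $W\in\mathcal O$ is invertible in $D$, so that $\det W$ is a nonzero polynomial. Consequently, every nonzero $\omega\in\mathcal L$ satisfies
\[
\|\omega\|^n\geq|\det\omega|\geq1.
\]
By Proposition \ref{pro:mahler}, $\mathcal L$ has a basis whose elements have norm at most $\Delta$. Conjugating by $b$, we get the result with $C=|s|\Delta$.
\end{proof}

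\begin{teo}[Compactness]\label{teo:compact}
There are kernels $g_1,\dots,g_r$, a compact set $\mathcal B$ of invertible diagonal matrices over $K$, and a compact set $\mathcal U\subset\GL_n(K_E)$ such that
\begin{equation}\label{eq:structure}
\Omega(D)=\{\,bug_i\Gamma:\ b\in\mathcal B,\ u\in\mathcal U,\ 1\leq i\leq r,\ \det(bug_i)=1\,\}.
\end{equation}
In particular, $\Omega(D)$ is compact.
\end{teo}
\begin{proof}
Let $h\in G$ be $D$-symmetric, and take the $W_i$ of Proposition \ref{pro:band}. For a nonzero $x\in\cR^n$, the polynomial vectors $W_ix$ span $K^n$. Choose $n$ independent ones. The connection formula \eqref{eq:conn} gives $\|hW_ix\|\leq C\|hx\|$, and therefore
\[
1\leq|\det(hW_{i_1}x,\dots,hW_{i_n}x)|\leq(C\|hx\|)^n.
\]
Thus all nonzero vectors of $h\cR^n$ have norm at least $1/C$. By Proposition \ref{pro:mahler} there is $\gamma\in\Gamma$ with $\|h\gamma\|\leq C^{n-1}$. As $\det(h\gamma)=1$, the inverse of $h\gamma$ is bounded too. Hence, the polynomial matrices
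\[
\gamma^{-1}W_i\gamma=(h\gamma)^{-1}(hW_ih^{-1})(h\gamma)
\]
have norms bounded in terms of $D$ alone. So the algebra $\gamma^{-1}D\gamma$ belongs to a finite list $\gamma_1^{-1}D\gamma_1,\dots,\gamma_r^{-1}D\gamma_r$, with $\gamma_i\in\Gamma$, that does not depend on $h$.

Put $g_i=g\gamma_i$, with $g$ as in \eqref{eq:g}. Suppose that $\gamma^{-1}D\gamma=\gamma_i^{-1}D\gamma_i$, and let $v=b^{-1}h\gamma g_i^{-1}$, with $b$ as in \eqref{eq:sym}. Both $v$ and $v^{-1}$ are bounded in terms of $D$. Conjugation by $v$ sends $gDg^{-1}$ into $M_n(K_E)$, and $gDg^{-1}$ spans $M_n(K_E)$ over $K_E$. By (F1), $v=cu$ with $c\in K^*$ and $u\in\GL_n(K_E)$, and we can normalize $\|u\|=1$. Then $c$, $c^{-1}$ and $u^{-1}$ are bounded. Since $h\gamma=(cb)ug_i$, this proves the inclusion $\subset$ in \eqref{eq:structure}. Conversely, every kernel $bug_i\gamma_i^{-1}=bug$ is $D$-symmetric.
\end{proof}

\subsection{Entropy and closed orbits}
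For $0<\varepsilon<1$, let $\mathcal N_\varepsilon$ be the compact open subgroup of $\GL_n(K)$ defined by $\|v-I_n\|\leq\varepsilon$. Two points $\xi,\xi'\in X$ are said to be $\varepsilon$-close if $\xi'\in(\mathcal N_\varepsilon\cap G)\xi$. These relations define the uniform structure of any compact subset of $X$, so they can be used to compute topological entropy \cite{Wal}. For $a\in A$ we write $\Lambda(a)=\|a\|\,\|a^{-1}\|$.

\begin{pro}\label{pro:entropy}
The topological entropy of $a\in A$ on $\Omega(D)$ is at most $\dfrac{n^2}{e}\log\Lambda(a)$.
\end{pro}
\begin{proof}
Fix $\varepsilon$ and let $T\geq1$. Take two points $\xi=bug_i\Gamma$ and $\xi'=b'u'g_i\Gamma$ of \eqref{eq:structure}, and suppose that
\[
b'b^{-1}\in\mathcal N_\varepsilon,\qquad bu'u^{-1}b^{-1}\in\mathcal N_{\varepsilon\Lambda(a)^{-T}}.
\]
The product of these two matrices lies in $G$ and sends $\xi$ to $\xi'$. The first one commutes with $a$. Hence, $a^l\xi$ and $a^l\xi'$ are $\varepsilon$-close for $0\leq l\leq T$.

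The first condition splits $\mathcal B$ into a number of classes that does not depend on $T$. The second one holds if $\|u'-u\|\leq\kappa\Lambda(a)^{-T}$, for a constant $\kappa>0$ independent of $T$. A bounded subset of $K_E$ is covered by $O(\rho^{-1/e})$ balls of radius $\rho\leq1$. So $\Omega(D)$ is covered by $O(\Lambda(a)^{Tn^2/e})$ sets whose points stay $\varepsilon$-close up to time $T$.
\end{proof}

\begin{pro}[Descent of closed orbits]\label{pro:descent}
Suppose that $\delta=\diag(\epsilon_1,\dots,\epsilon_n)\in A$ fixes a point of $\Omega(D)$, and that the numbers $|\epsilon_i|$ are distinct. Then $\epsilon_1$ is algebraic over $\F(t)$. Moreover, $\F(t,\epsilon_1)\cap K_E$ contains an extension $M$ of $E$, of degree $n$, in which $s$ has $n$ simple poles.
\end{pro}
\begin{proof}
Let the point be $h\Gamma$, with $h$ a $D$-symmetric kernel. Then $\gamma=h^{-1}\delta h\in\Gamma$, and $\epsilon_1$ is an eigenvalue of $\gamma$, so it is algebraic.

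For each integer $l$ the kernel $h\gamma^l=\delta^lh$ is $D$-symmetric. By Proposition \ref{pro:band}, $\gamma^lD\gamma^{-l}$ has an $E$-basis of polynomial matrices of norm at most $C\|h\|\,\|h^{-1}\|$. So there are finitely many such algebras, and $\gamma^l$ normalizes $D$ for some $l\geq1$. By (F1) there is $d\in D^*$ such that $d^{-1}\gamma^l$ commutes with $D$. By Remark \ref{rem:basic}, $d^{-1}\gamma^l$ is a scalar $c\in\F(t)^*$.

The matrix $hdh^{-1}=c^{-1}\delta^l$ is diagonal and lies in $bM_n(K_E)b^{-1}$. Thus its $n$ distinct diagonal entries $c^{-1}\epsilon_i^l$ belong to $K_E$. The minimal polynomial of $d$ over $E$ is irreducible and has degree at most $n$, because $D$ is a division algebra of degree $n$. It has these $n$ roots, so its degree is $n$ and it splits into distinct linear factors over $K_E$. This means that the infinite place of $E$ splits completely in $M=E(c^{-1}\epsilon_1^l)$.
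\end{proof}

\section{Geronimus towers}\label{s:tower}

We denote by $u\mapsto u^{[k]}$ the $\F$-linear embedding of $K$ into itself given by $t\mapsto t^k$. It acts on matrices entry by entry.

\begin{defi}\label{def:tower}
A \emph{Geronimus tower} is a triple $(D,k,W)$. Here $D$ is an algebra of symmetries over a field $E=\F_0(t^e)$, the integer $k\geq2$ is prime to $p$, and $W\in\GL_n(\F(t))$ satisfies
\begin{equation}\label{eq:tower}
WD^{[k]}W^{-1}\subset D.
\end{equation}
For $j\geq0$ we put $s_j=t^{ek^j}$, $E_j=\F_0(s_j)$, $K_j=\F_0((1/s_j))$, and
\[
D_0=D,\qquad D_{j+1}=WD_j^{[k]}W^{-1}.
\]
\end{defi}

\begin{pro}\label{pro:nested}
For a Geronimus tower the following holds.
\begin{enumerate}
\item $D_j$ is an algebra of symmetries over $E_j$, and $\Omega(D_{j+1})\subset\Omega(D_j)$.
\item If $g$ is $D_j$-symmetric, the Geronimus transformation $\check g$ given by $\check gW=g^{[k]}$ is $D_{j+1}$-symmetric.
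\end{enumerate}
\end{pro}
\begin{proof}
The substitution maps $E_j$ onto $E_{j+1}$ and $K_j$ onto $K_{j+1}$. This gives the first claim of (1) and, because $\check gD_{j+1}\check g^{-1}=(gD_jg^{-1})^{[k]}$, it also gives (2). From \eqref{eq:tower} and induction we get $D_{j+1}\subset D_j$. By Remark \ref{rem:basic} the $E_j$-span of $D_{j+1}$ has dimension $n^2$, so it is $D_j$. As $K_j$ contains both $E_j$ and $K_{j+1}$, a $D_{j+1}$-symmetric kernel is $D_j$-symmetric.
\end{proof}

\subsection{Existence of towers}

\begin{pro}\label{pro:exist}
For every finite field $\F$ and every $n\geq2$ there is a Geronimus tower with $\F_0=\F$ and $e=n$.
\end{pro}
\begin{proof}
We write $s=t^n$, $E=\F(s)$ and $n=p^\mu n'$, with $p\nmid n'$. Choose $d\geq1$ such that $Q=q^d\equiv1\pmod{n'}$. Let $c$ be a generator of $\F_Q^*$, and $w$ its minimal polynomial over $\F$, which has degree $d$. By (F2) there is a central division algebra $D$ of degree $n$ over $E$ with invariants
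\[
\tfrac1n\ \text{ at the place } s=0,\qquad -\tfrac1n\ \text{ at the place } w(s)=0,\qquad 0\ \text{ elsewhere}.
\]
It splits at infinity.

First, we check that $\F(t)$ splits $D$. The place $s=0$ is totally ramified in $\F(t)$. If $\beta^{n'}=c$, then $\beta^{Q-1}=c^{(Q-1)/n'}$ is a primitive $n'$-th root of unity, so the roots of $x^{n'}-c$ are all conjugate over $\F_Q$. Hence, $x^n-c$ has $n'$ distinct roots, all conjugate over $\F_Q$ and each of multiplicity $p^\mu$. Thus there is exactly one place of $\F(t)$ above $w(s)=0$, and its local degree is $n$. By (F2), $D\otimes_E\F(t)\cong M_n(\F(t))$. We use this isomorphism to regard $D$ as an algebra of symmetries.

Second, we choose $k$. By (F4) there is a prime $k$ such that $q$ has order $7nd(Q-1)$ modulo $k$. Then $k\neq p$, $k\equiv1\pmod n$ and $c^k=c$. The algebra $D^{[k]}$ has center $\F(s^k)$, and invariants $\frac1n$ at $s^k=0$ and $-\frac1n$ at $w(s^k)=0$. Let us compute the invariants of its extension to $E$. At $s=0$ we get $\frac kn\equiv\frac1n$. The roots of $w(x^k)$ are simple. They are the products $\zeta c'$ with $\zeta^k=1$ and $w(c')=0$.
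\begin{itemize}
\item Those with $\zeta=1$ give the place $w(s)=0$. Its local degree is one, so its invariant is $-\frac1n$.
\item If $\zeta\neq1$, then $\F(\zeta c')$ contains $(\zeta c')^k=c'$, so it equals $\F_Q(\zeta)$. The local degree is $[\F_Q(\zeta):\F_Q]=7n(Q-1)$, and the invariant is $0$.
\end{itemize}
Consequently, the subalgebra $E\,D^{[k]}\cong D^{[k]}\otimes_{\F(s^k)}E$ of $M_n(\F(t))$ is isomorphic to $D$ over $E$. Both algebras span $M_n(\F(t))$, so the isomorphism extends to an automorphism of $M_n(\F(t))$ over $\F(t)$. By (F1) this is conjugation by some matrix $W$, which satisfies \eqref{eq:tower}.
\end{proof}

\subsection{The limit set of a tower}

\begin{teo}[Failure of rigidity]\label{teo:main}
Let $n\geq3$. For any Geronimus tower, the set
\[
\Omega=\bigcap_{j\geq0}\Omega(D_j)\subset\SL_n(K)/\SL_n(\F[t])
\]
is nonempty, compact and $A$-invariant, and has the following properties.
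\begin{enumerate}
\item Every $a\in A$ has zero topological entropy on $\Omega$.
\item $\Omega$ contains no closed $A$-orbit.
\item $\Omega$ has no closed subset of the form $AH\xi$, where $\xi\in X$ and $H\subset G$ is a closed subgroup normalized by a cocompact subgroup of $A$.
\end{enumerate}
In particular, such a set exists for every finite field and every $n\geq3$.
\end{teo}
\begin{proof}
By Remark \ref{rem:basic}, Theorem \ref{teo:compact} and Proposition \ref{pro:nested}, the $\Omega(D_j)$ form a decreasing sequence of nonempty compact invariant sets. This gives the first claim. The last one follows from Proposition \ref{pro:exist}.

(1) By Proposition \ref{pro:entropy}, the entropy is at most $n^2e^{-1}k^{-j}\log\Lambda(a)$ for every $j$.

(2) Suppose that $\xi\in\Omega$ has a closed orbit. The orbit is compact, so the stabilizer of $\xi$ is cocompact in $A$. Hence, it contains a matrix $\diag(\epsilon_1,\dots,\epsilon_n)$ with distinct $|\epsilon_i|$. Consider the function field $L=\F(t,\epsilon_1)$, which does not depend on $j$.

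For each $j$, Proposition \ref{pro:descent} gives a function field $M_j\subset L\cap K_j$ in which $s_j$ has $n$ simple poles. Let $M_j'=M_j(s_0)\subset L\cap K_0$. Both fields have $\F_0$ as field of constants. Since $s_0^{k^j}=s_j$ and $p\nmid k$, the extension $M_j'/M_j$ is separable of degree $k^j$, and the $n$ poles of $s_j$ are totally ramified in it. From (F3) we get
\[
2\gen(L)-2\ \geq\ 2\gen(M_j')-2\ \geq\ -2k^j+n(k^j-1)=(n-2)k^j-n.
\]
For $n\geq3$ the right hand side tends to infinity with $j$, a contradiction.

(3) Assume that $AH\xi\subset\Omega$ is closed. Suppose first that $H\cap A$ is open in $H$. Then $AH\xi$ is a countable union of $A$-orbits, each of them $\sigma$-compact. Take a minimal nonempty compact invariant subset of $AH\xi$. By Baire's theorem one of its orbits is open in it, and by minimality that orbit is the whole subset. This contradicts (2).

Otherwise, there are $v_l\in H\setminus A$ with $v_l\to I_n$. Choose $a\in A$ that normalizes $H$ and whose diagonal entries have distinct absolute values. Conjugation by $a$ fixes the diagonal entries of a matrix, and either expands or contracts each of the other entries. After passing to a subsequence, and perhaps replacing $a$ by $a^{-1}$, each $v_l$ has a nonzero entry that is expanded.

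As $\Omega$ is compact, there is $\eta>0$ with $\eta\Lambda(a)<1$ such that no nontrivial element of $\mathcal N_{\eta\Lambda(a)}\cap G$ fixes a point of $\Omega$. Conjugate $v_l$ by the first positive power of $a$ for which some expanded entry has absolute value at least $\eta$. A limit point $u\in H$ of these conjugates satisfies $\eta\leq\|u-I_n\|\leq\eta\Lambda(a)$, and all the nonzero entries of $u-I_n$ are in expanded positions. Thus, for $u_l=a^{-l}ua^l\in H$ we have
\[
\|u_l-I_n\|<\|u-I_n\|,\qquad l\geq1.
\]
Consider the $2^T$ points $u_T^{\alpha_T}\cdots u_1^{\alpha_1}\xi\in\Omega$, with $\alpha_l\in\{0,1\}$. Given two of them, let $l$ be the least index at which the exponents differ. Their images under $a^l$ differ by a factor $v'u^{\pm1}v''$, where $v'$ and $v''$ are closer to $I_n$ than $u$ is. This factor is at distance exactly $\|u-I_n\|$ from $I_n$. By the choice of $\eta$, the two images are not $\frac\eta2$-close. So the entropy of $a$ on $\Omega$ is at least $\log2$, which contradicts (1).
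\end{proof}

\begin{coro}[The conjectures of Cassels--Swinnerton-Dyer and Margulis]\label{coro:main}
For every finite field $\F$ and every $n\geq3$ the following holds.
\begin{enumerate}
\item There is a product of $n$ independent linear forms over $\F((1/t))$ that is not rational and is bounded away from zero on $\F[t]^n\setminus\{0\}$.
\item There is a relatively compact $A$-orbit in $X$ whose closure contains no closed orbit and is not homogeneous in the sense of Theorem \ref{teo:main}(3).
\item There is a compactly supported $A$-invariant ergodic probability measure on $X$ that has zero entropy for every $a\in A$ and whose support has the two properties in (2).
\end{enumerate}
\end{coro}
\begin{proof}
Any $h\Gamma\in\Omega$ gives (2) and, by Proposition \ref{pro:forms}, the form $f_h$ gives (1). The abelian group $A$ has an ergodic invariant probability measure on the compact set $\Omega$. Its entropy vanishes by the variational principle \cite{Wal}.
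\end{proof}

\begin{rem}
The groups $H$ in Theorem \ref{teo:main}(3) include those defined over closed subfields of $K$, which appear in \cite{ELM}. So these groups and the closed orbits do not account for all the ergodic measures. The construction has no real counterpart, because $\mathbb R$ has no proper closed subfield.
\end{rem}

\section{Applications: explicit perfect kernels}\label{s:app}

\subsection{An infinite product of Geronimus factors}
Let $\F_0=\F_r$ and $\F=\F_{r^n}$, with $n\geq3$. Let $\sigma$ be the $r$-th power map of $\F$, acting on $K$ through the coefficients. Its fixed field is $K_0=\F_r((z))$. Choose a prime $k\neq p$ such that $n$ divides the order of $r$ modulo $k$, see (F4). Each irreducible factor of $(1-z^k)/(1-z)$ over $\F_r$ splits over $\F$ into $n$ conjugate factors. Hence, there is $\psi\in\F[z]$ with $\psi(0)=1$ and
\[
\psi\,\sigma(\psi)\cdots\sigma^{n-1}(\psi)=\frac{1-z^k}{1-z}.
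\]

\begin{defi}
Let $\lambda_1,\dots,\lambda_n$ be a basis of $\F$ over $\F_r$. We put
\[
y=\prod_{l\geq0}\frac1{\psi(z^{k^l})},\qquad \theta(u)=y\,\sigma(u),\qquad g=\big(\theta^j(\lambda_i)\big)_{1\leq i\leq n,\ 0\leq j<n}.
\]
\end{defi}

The map $\theta:K\to K$ is $K_0$-linear and preserves absolute values. The product $y\,\sigma(y)\cdots\sigma^{n-1}(y)$ telescopes, so that $\theta^n$ is multiplication by $1-z$. At $z=0$ the matrix $g$ is the nonsingular Moore matrix $(\sigma^j\lambda_i)$. Thus $g\in\GL_n(\F[[z]])$.

\begin{teo}\label{teo:product}
The kernel $g$ is perfect and $f_g$ is not rational. After multiplying its first row by $1/\det g$, it gives a point of the limit set of a Geronimus tower.
\end{teo}
\begin{proof}
Let $\mathbf e_0,\dots,\mathbf e_{n-1}$ be the standard basis. Define $S$ by $S\mathbf e_j=\mathbf e_{j+1}$ for $j<n-1$ and $S\mathbf e_{n-1}=(1-z)\mathbf e_0$. For $u\in\F(t)$, put $\langle u\rangle=\diag(u,\sigma u,\dots,\sigma^{n-1}u)$. Since $S^n=(1-z)I_n$ and $\langle u\rangle S=S\langle\sigma u\rangle$, the set
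\[
D=\Big\{W_x:=\sum_{j=0}^{n-1}S^j\langle x_j\rangle\ :\ x\in\F(t)^n\Big\}
\]
is a cyclic algebra over $E=\F_r(t)$. Its parameter $1-z$ has a simple zero at the place $t=1$, which is inert in $\F(t)$. So its invariant there has order $n$, and $D$ is a division algebra.

We have $(g\langle u\rangle)_{ij}=\theta^j(u\lambda_i)$ and $(gS)_{ij}=\theta^j(\theta\lambda_i)$. The $\lambda_i$ form a basis of $K$ over $K_0$, and $\theta$ is $K_0$-linear. Hence, the resolvents of $\langle u\rangle$ and $S$ lie in $M_n(K_0)$. Therefore, $D$ is an algebra of symmetries and $gDg^{-1}\subset M_n(K_0)$. Expanding in an $E$-basis of $D$, and using $\F(t)\cap K_0=E$, we see that
\begin{equation}\label{eq:Dg}
D=\{M\in M_n(\F(t)):gMg^{-1}\in M_n(K_0)\}.
\end{equation}

From $y\psi=y^{[k]}$ we get the Geronimus equation
\[
gW=g^{[k]},\qquad W=\diag\big(1,\ \psi,\ \psi\,\sigma(\psi),\ \dots,\ \psi\,\sigma(\psi)\cdots\sigma^{n-2}(\psi)\big).
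\]
Thus $gWD^{[k]}W^{-1}g^{-1}=(gDg^{-1})^{[k]}\subset M_n(K_0)$, and \eqref{eq:Dg} shows that $(D,k,W)$ is a tower. By Proposition \ref{pro:nested}(2), $g$ is $D_j$-symmetric for all $j$. So it gives a point of $\Omega$, and $f_g$ is not rational by Theorem \ref{teo:main} and Proposition \ref{pro:forms}.

Finally, let $x\in\cR^n$ be nonzero. The Christoffel transformation by $W_x$ has entries
\[
(gW_x)_{il}=\sum_{j=0}^{n-1}\sigma^l(x_j)\,\theta^{j+l}(\lambda_i)=\theta^l\big((gx)_i\big).
\]
All the entries of its $i$-th row have absolute value $|(gx)_i|$, so $|\det W_x|\leq|f_g(x)|$. The factor $1-z$ occurs only in the first $n-1$ rows of $W_x$. Hence $t^{n-1}\det W_x$ is a polynomial, and it is nonzero because $D$ is a division algebra. We conclude that $|f_g(x)|\geq q^{1-n}$, and Proposition \ref{pro:gram} applies.
\end{proof}

\begin{rem}
The last step is akin to the norm argument for Gabidulin codes \cite{Gab}. The smallest instance is $n=3$, $\F=\F_8$, $k=7$ and $\psi=1+\eta z+z^2$, where $\eta^3+\eta^2+1=0$.
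\end{rem}

\subsection{Algebraic kernels in characteristic two}
Now let $p=2$ and $n=3$. Here quasidefiniteness can be proved with no symmetry assumption. Let $V=(v_{ij})$ be a $3\times3$ matrix over $\F$, with columns indexed by $j\in\{0,1,2\}$, all of whose minors are nonzero.

\begin{defi}
For a nonzero $f\in\F[y,y^{-1}]$, the width $\wdt(f)$ is the difference between its largest and smallest exponents. Its sections $f_0,f_1,f_2$ collect the terms whose exponents are congruent to $0,1,2$ modulo $3$. We put
\[
F_i=\sum_{j=0}^2v_{ij}f_j\neq0,\qquad \nu_V(f)=\sum_{i=1}^3\ord_{y=1}F_i.
\]
\end{defi}

\begin{ma}\label{lemma:two}
We have $\nu_V(f)\leq\wdt(f)$.
\end{ma}
\begin{proof}
We use induction on $\wdt(f)$, for all $V$ at once. If $f$ is a monomial, so are the $F_i$, and both sides vanish. Let $\wdt(f)\geq1$ and $m_i=\ord_{y=1}F_i$.

In characteristic two the operator $y\frac{d}{dy}$ keeps the terms with odd exponent and kills the others. So we can define a Laurent polynomial $\tilde f$ by
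\[
y\,(f_0f_1+f_0f_2+f_1f_2)'=y\,\tilde f(y^2).
\]
The three products $f_jf_{j'}$ have their exponents in different classes modulo $3$. Thus they give the three sections of $\tilde f$, in some order.

Suppose that $\tilde f\neq0$. Then $\wdt(\tilde f)\leq\wdt(f)-1$. Since $(f_j^2)'=0$, for $i<i'$ we have
\[
y(F_iF_{i'})'=\sum_{j<j'}(v_{ij}v_{i'j'}-v_{ij'}v_{i'j})\,y(f_jf_{j'})'=:y\,\tilde F_{ii'}(y^2).
\]
So the $\tilde F_{ii'}$ are the combinations of the sections of $\tilde f$ given by the matrix $\tilde V$ of $2\times2$ minors of $V$, with its columns permuted. By Jacobi's identity all the minors of $\tilde V$ are nonzero. As $y^2-1=(y-1)^2$, we get $2\ord_{y=1}\tilde F_{ii'}\geq m_i+m_{i'}-1$, that is,
\[
\ord_{y=1}\tilde F_{ii'}\geq\Big\lfloor\frac{m_i+m_{i'}}2\Big\rfloor.
\]
At most two of the three sums $m_i+m_{i'}$ are odd. Therefore, by induction,
\[
\nu_V(f)-1\leq\nu_{\tilde V}(\tilde f)\leq\wdt(\tilde f)\leq\wdt(f)-1.
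\]

Suppose now that $\tilde f=0$. Then all $(f_jf_{j'})'$ vanish, so the quotients of the nonzero $f_j$ lie in $\F(y^2)$. We can write $f_j=u\,\phi_j(y^2)$ with coprime Laurent polynomials $\phi_j$. Here $u$ is a greatest common divisor of the $f_j$, so it has the form $y^lU(y^3)$. It follows that the $\phi_j$ are the sections of $\phi=\phi_0+\phi_1+\phi_2$, in some order, and that
\[
\wdt(f)=3\wdt(U)+2\wdt(\phi).
\]
In particular, $\wdt(\phi)<\wdt(f)$. Let $V'$ be the corresponding column permutation of $V$. By induction,
\[
\nu_V(f)=3\ord_{y=1}U+2\nu_{V'}(\phi)\leq3\wdt(U)+2\wdt(\phi)=\wdt(f).\qedhere
\]
\end{proof}

\begin{teo}\label{teo:two}
Let $y=(1+z)^{1/3}\in1+z\F_2[[z]]$. The kernel $g=V\diag(1,y,y^2)$ is perfect, that is,
\[
\prod_{i=1}^3\big|v_{i0}x_0+v_{i1}\,y\,x_1+v_{i2}\,y^2x_2\big|\geq q^{-2}\qquad\text{for all }x\in\F[t]^3\setminus\{0\}.
\]
If $q$ is an odd power of $2$, the form $f_g$ is not rational.
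\end{teo}
\begin{proof}
Let $P\in\F[z]^3$ be nonzero and of degree less than $N$. As $z=y^3-1$, the polynomial $f=P_0+yP_1+y^2P_2$ in $y$ is nonzero and has width at most $3N-1$. Moreover, $(gP)_i=F_i$, and the orders at $z=0$ and at $y=1$ agree. By Lemma \ref{lemma:two}, $\sum_i\ord_z(gP)_i\leq3N-1$. So $\mathcal G^{m,N}$ is nonsingular whenever $|m|=3N$.

Assume that $f_g$ is rational, and let $\varrho$ be a primitive cube root of unity. The automorphism $y\mapsto\varrho y$ of $\overline\F(y)$ fixes $\overline\F(t)$. Hence, it permutes the linear factors of $f_g$ up to scalars. Thus $v_{i1}/v_{i0}=\varrho\,v_{11}/v_{10}$ for some $i$, and $\varrho\in\F$. This is impossible if $q$ is an odd power of $2$.
\end{proof}

\begin{rem}
For $q\geq8$ one can take for $V$ a Cauchy matrix $v_{ij}=1/(\alpha_i+\beta_j)$, built on six distinct elements of $\F$. So, for $q=8,32,128,\dots$, the Cassels--Swinnerton-Dyer conjecture already fails for forms with coefficients in a cubic extension of $\F(t)$.
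\end{rem}

\appendix
\section{Table of results}\label{appendix}

\begin{center}
\begin{tabular}{@{}lll@{}}
\toprule
\textsc{Kernels} & \textsc{Range} & \textsc{Result}\\
\midrule
$D$-symmetric & all $q$, $n\geq2$ & compact invariant set, Theorem \ref{teo:compact}\\
limit set of a tower & all $q$, $n\geq3$ & no closed orbit, zero entropy, Theorem \ref{teo:main}\\
$gW=g^{[k]}$ & $q=r^n$, $n\geq3$ & perfect and not rational, Theorem \ref{teo:product}\\
$V\diag(1,y,y^2)$ & $q=8,32,128,\dots$, $n=3$ & perfect, algebraic and not rational, Theorem \ref{teo:two}\\
\bottomrule
\end{tabular}
\end{center}

\end{document}
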